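\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\RE}{Re}

\begin{document}
\allowdisplaybreaks

\title{\textbf{Anderson localization at all energies for elliptic operators in a randomly perforated strip}}
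\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Laplacian in an infinite planar strip with a row of random holes carrying Dirichlet, Neumann or Robin conditions. A random potential may be present as well. If the size of the holes has a continuous distribution, then almost surely there is no absolutely continuous spectrum, and the Green function decays exponentially at almost every energy. If, in addition, a parameter that enters monotonically has a density, for instance the radius of a Dirichlet hole, then the whole spectrum is pure point and all eigenfunctions decay exponentially. There is no restriction on the energy, on the strength of the disorder or on the width of the strip. The same theorems cover the continuum Anderson model in a strip.
\end{abstract}

\section{Introduction}

Perforation along a curve or a surface is a standard setting of homogenization theory. For waveguides it was studied by Borisov, Cardone and Durante \cite{BCD}. They took an infinite planar strip with a non-periodic row of small holes, each hole carrying one of the three classical boundary conditions. They proved that the operator converges in the norm resolvent sense as the row becomes finer, and they deduced the convergence of the spectrum. Norm resolvent convergence has since been established for many other perforations, see \cite{BK}, \cite{BM}, \cite{DCR}, \cite{KP}. For the homogenization of randomly perforated domains we refer to \cite{Sa} and the works cited there.

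These results locate the spectrum but do not determine its type. For a waveguide the type is essential, since it decides whether a particle can travel along the strip. In the simplest situation the homogenized operator is invariant under translations, so its spectrum is absolutely continuous and the homogenized waveguide conducts. It is natural to ask whether the waveguide with an actual non-periodic perforation conducts too.

For random structures the expected answer is negative at every energy. For ordinary differential and difference operators this is a theorem \cite{GMP}, \cite{KuS}, \cite{DSS}. It is also a theorem for lattice strips \cite{Go}, \cite{KLS}, \cite{MS}, and there are results for finite systems of ordinary differential equations \cite{Bo1}. These problems have finitely many transverse channels. For strips and systems the proofs rest on products of random matrices \cite{GM} or on the theory of Kotani and Simon \cite{Ko}, \cite{KoS}.

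Much less is known for partial differential operators. The general methods give localization near spectral edges or at large disorder, see \cite{CH}, \cite{GK}. For waveguides, Kleespies and Stollmann \cite{KS} proved localization near the bottom of the spectrum of a strip with a random boundary. Borisov and Veseli\'c \cite{BV1}, \cite{BV2} studied the low-lying spectrum of weakly disordered waveguides. Localization at all energies in a continuum strip is a long-standing problem, see the survey \cite{Bo2}. To the best of our knowledge, it has not been solved for holes or for bounded potentials of arbitrary strength that couple the transverse modes. The obstacle is that there are infinitely many channels and the Cauchy problem is ill-posed, so that there are no transfer matrices to multiply.

In this paper we prove localization at all energies for both kinds of disorder. Our first result is the absence of absolutely continuous spectrum together with exponential decay of the Green function. It holds for holes of random size with any of the classical boundary conditions. Our second result is that the whole spectrum is pure point, with exponentially decaying eigenfunctions. It needs one random parameter on which the operator depends monotonically. The disorder may be arbitrarily weak. For example, the radii of circular Dirichlet holes may vary in an arbitrarily short interval.

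The proof is built on the transmission coefficient of the whole infinite strip. This quantity is invariant under shifts, and so it is not random. It is also meromorphic in the size of each single hole. Therefore it keeps its value when finitely many holes are resized at will or removed, even if the resulting configuration has nothing to do with the original distribution. In this way we can insert a long periodic barrier made of sparse small holes, and the transmission coefficient must vanish. We then show that zero transmission excludes absolutely continuous spectrum, and that this forces exponential decay.

Several steps adapt known ideas. Barriers were used to exclude absolutely continuous spectrum in \cite{KKS} and \cite{SS}. Lemma~\ref{lm5.4} is a stationary form of Guarneri's bound on spreading \cite{Gu}. Lemma~\ref{lm6.1} uses the semicontinuity of the absolutely continuous spectrum in the spirit of \cite{LS}, and it replaces Kotani theory. The last step is spectral averaging as in \cite{SW}, \cite{CH}, through a version of the Birman--Solomyak formula \cite{BS}.

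The paper is organized as follows. Section~2 contains the model, the theorems and their discussion. Section~3 reduces the problem to the cross-sections of the strip. In Section~4 we construct the barriers. Sections~5 and~6 prove the first theorem, and Section~7 proves the second.

\section{Problem and main results}

Let $x=(x_1,x_2)$, $\Omega:=\R\times(0,d)$ and $Q_k:=(k,k+1)\times(0,d)$, $k\in\Z$. The width $d>0$ is arbitrary, so the choice of the unit step is no restriction. We fix $b\in(0,\frac12)$.

A \emph{cell} is a collection $c=(\theta^0,\theta^1,a,V)$ of the following objects. The sets $\theta^0$ and $\theta^1$ are the Dirichlet and the Robin holes. They are disjoint, possibly empty, compact subsets of $(b,1-b)\times(0,d)$, and each is a finite union of disjoint closures of $C^2$-domains. The set $Q_0\setminus(\theta^0\cup\theta^1)$ is connected. The functions $a\in L_\infty(\p\theta^1)$ and $V\in L_\infty(Q_0)$ are real. The \emph{empty cell} $c_\circ$ has no holes and $V=0$.

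Given a sequence of cells $\bc=(c_k)_{k\in\Z}$, we place $c_k$ in $Q_k$ and denote the perforated strip by $\Omega^\bc$. Let $\cH$ be the self-adjoint operator in $L_2(\Omega^\bc)$ associated with the form
\[
\fh(u,v):=\int_{\Omega^\bc}\big(\nabla u\cdot\nabla\overline v+Vu\overline v\big)\,dx+\int_{\text{Robin holes}}a\,u\overline v\,ds .
\]
The last integral is over the boundaries of the Robin holes. The form domain consists of the functions in $W_2^1(\Omega^\bc)$ that vanish on $\p\Omega$ and on the boundaries of the Dirichlet holes. The case $a=0$ gives the Neumann condition. We write $R(z):=(\cH-z)^{-1}$, and $\chi_k$ stands for the indicator of $Q_k$.

The cells are random. As usual, the resolvents are assumed to depend measurably on the random parameters.

\begin{enumerate}
\item[(A1)] The cells $c_k$ are independent and identically distributed. There is a non-random constant $C_0$ such that $|V|\leqslant C_0$, there is an extension operator $W_2^1(Q_0\setminus\theta^1)\to W_2^1(Q_0)$ of norm at most $C_0$, and
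\[
\int_{\p\theta^1}|a||u|^2\,ds\leqslant\tfrac12\|\nabla u\|^2_{L_2(Q_0\setminus\theta^1)}+C_0\|u\|^2_{L_2(Q_0\setminus\theta^1)},\qquad u\in W_2^1(Q_0\setminus\theta^1).
\]
\end{enumerate}

We consider three types of one-parameter families of cells $c(t)$, $t\in\cI$.
\begin{enumerate}
\item[(H)] $\cI=(0,1)$, $V=0$, and there is a single hole $y+t\omega$. Here $\omega$ is the closure of a simply connected $C^2$-domain containing the origin. The hole carries the Dirichlet condition or the Robin condition with a constant coefficient.
\item[(V)] $\cI=\R$ and $V=V_0+tW$, while the holes and $a$ are fixed. The function $W\geqslant0$ is bounded, and it is positive on a non-empty open set outside the holes.
\item[(R)] $\cI=\R$ and $a=a_0+t$, while the holes and $V$ are fixed and $\theta^1\neq\emptyset$.
\end{enumerate}
We say that the law of the cell \emph{contains} a family of a given type if the cell can be realized as $c(\xi,t)$ with the following properties. The pair $(\xi,t)$ is random, $\xi$ takes values in a standard Borel space, and for $\xi$ in a set $\Xi$ of positive probability $c(\xi,\cdot)$ is a family of this type and $t\in\cI$. The conditional laws of $t$ given $\xi\in\Xi$ are called the \emph{laws of the parameter}. Nothing beyond (A1) is required for $\xi\notin\Xi$.

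\begin{enumerate}
\item[(A2)] The law of the cell contains a family of one of the following kinds, and the laws of the parameter have no atoms:
\begin{enumerate}
\item[(i)] type (H);
\item[(ii)] type (V) with no holes and $V_0=0$;
\item[(iii)] type (V) with $W>0$ in some rectangle $(s_1,s_2)\times(0,d)$.
\end{enumerate}
\end{enumerate}

\begin{theorem}\label{th1}
Suppose (A1) and (A2). Then almost surely $\cH$ has no absolutely continuous spectrum. Moreover, there is a non-random function $\varkappa:\R\to(0,+\infty]$ such that for almost every $E\in\R$, almost surely,
\begin{equation}\label{2.1}
\limsup_{|n|\to\infty}\frac1{|n|}\ln\|\chi_nR(E+\iu0)\chi_0\|\leqslant-\varkappa(E).
\end{equation}
\end{theorem}

The second theorem needs a parameter that enters monotonically. It may differ from the parameter in (A2).

\begin{enumerate}
\item[(A3)] The law of the cell contains a family of one of the following kinds, and the laws of the parameter are absolutely continuous: type (H) with the Dirichlet condition and $\omega$ star-shaped with respect to the origin; type (V); type (R).
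\end{enumerate}

\begin{theorem}\label{th2}
Suppose (A1), (A2) and (A3). Then almost surely the spectrum of $\cH$ is pure point, and every eigenfunction $u$, with eigenvalue $E$, satisfies
\begin{equation}\label{2.2}
\limsup_{|n|\to\infty}\frac1{|n|}\ln\|u\|_{L_2(Q_n\cap\Omega^\bc)}\leqslant-\varkappa(E)<0 .
\end{equation}
\end{theorem}

We single out the basic special cases.

\begin{corollary}\label{cor}
Let $t_k$ be bounded independent identically distributed random variables whose law has a non-zero absolutely continuous part. Each of the following operators has, almost surely, pure point spectrum and exponentially decaying eigenfunctions.
\begin{enumerate}
\item The Dirichlet Laplacian in $\Omega$ with the discs of radii $t_k$ centered at $(k+\frac12,d_0)$ removed, where $0<t_k\leqslant r<\min\{\frac12,d_0,d-d_0\}$.
\item The operator $-\Delta+\sum_k t_kW(x_1-k,x_2)$ in $\Omega$ with the Dirichlet condition, where $W\geqslant0$ is bounded, vanishes outside $Q_0$ and is positive on a non-empty open set.
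\item The previous operator plus any bounded real potential of period $1$ in $x_1$, provided $W>0$ in some rectangle $(s_1,s_2)\times(0,d)$.
\end{enumerate}
\end{corollary}

Let us comment on these statements. The mark $\xi$ may describe the position of the hole, its shape and its boundary condition. Thus the holes may follow a straight line or be scattered around it, and the boundary conditions may be mixed at random as in \cite{BCD}. Theorem~\ref{th2} applies as soon as a positive fraction of the cells contain a single star-shaped Dirichlet hole whose size has a density. It also applies to Robin holes whose size and coefficient have a joint density.

The theorems show what homogenization does not see. Place discs of radii $\varepsilon t_k$ at the points $(3\varepsilon k,d/2)$, with $t_k$ uniformly distributed in $[\frac12,1]$, and impose the Dirichlet condition. By \cite[Theorem~2.1]{BCD}, the resolvent differs by $O(\varepsilon^{1/2})$ in norm from that of the Laplacian with the Dirichlet condition on the line $x_2=d/2$. The latter operator has purely absolutely continuous spectrum. By Corollary~\ref{cor} and rescaling, for each small $\varepsilon>0$ the perforated operator almost surely has a basis of exponentially decaying eigenfunctions. In particular, no wave packet escapes to infinity.

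We also state the limits of our results. We do not treat discrete laws, such as the Bernoulli law. For purely Neumann holes without a potential we obtain Theorem~\ref{th1} only, since (A3) is not available. We do not prove dynamical localization in the sense of moments, and we give no lower bound for $\varkappa$.

In what follows $z=E+\iu\eta$ with $\eta>0$ unless stated otherwise, and $\fh_z(u,v):=\fh(u,v)-z(u,v)$. The Hilbert--Schmidt norm is $\|\cdot\|_2$, and $s_n(\cdot)$ are the singular values. The indicators of $\{x_1>k\}$ and $\{x_1<k\}$ are $\chi_{>k}$ and $\chi_{<k}$. The letter $C$ denotes constants whose values may change from line to line.

\section{Preliminaries}

In this section $\bc$ is any sequence of cells obeying the bounds in (A1) with some constant $C_0$. We express the resolvent through its traces on the sections $x_1=k$.

Let $\mu_j:=\pi j/d$ and $\phi_j(x_2):=(2/d)^{1/2}\sin\mu_jx_2$, $j\geqslant1$. Let $X$ be the Hilbert space of the sums $h=\sum h_j\phi_j$ with $\|h\|_X^2:=\sum\mu_j|h_j|^2<\infty$. The vectors $e_j:=\mu_j^{-1/2}\phi_j$ form an orthonormal basis of $X$. The trace $\gamma_k$ on $x_1=k$ is bounded from the form domain into $X$. By $R(z)\gamma_k^*h$ we mean the solution $u$ of $\fh_z(u,v)=(h,\gamma_kv)_X$, and we put
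\[
g(l,k)=g(z;l,k):=\gamma_lR(z)\gamma_k^* .
\]

Take an even function $\zeta\in C_0^\infty(-b,b)$ equal to one near zero, and define
\[
\cE_kh:=\zeta(x_1-k)\sum_jh_je^{-\mu_j|x_1-k|}\phi_j,\qquad \cF_k(z)h:=(-\Delta+V-z)\cE_kh\quad\text{for }x_1\neq k.
\]
The restrictions to the half-strips $\pm(x_1-k)>0$ are $\cE_k^\pm$ and $\cF_k^\pm$. The functions $\cE_ke_j$ are orthogonal in $L_2$ and have norms $O(1/j)$, and the same is true for $\Delta\cE_ke_j$ computed off the section. Hence, as operators from $X$ into $L_2$,
\begin{equation}\label{3.1}
s_n(\cE_k^\pm)+s_n(\cF_k^\pm(z))\leqslant C(1+|z|)/n .
\end{equation}
Integration by parts over a half-strip gives $\fh_z(\cE_k^\pm h,v)=(h,\gamma_kv)_X+(\cF_k^\pm(z)h,v)$.

Let $R_k^\pm(z)$ be the resolvent of the operator in the half-strip $\pm(x_1-k)>0$ with the Dirichlet condition on $x_1=k$. Let $\Pi_k^\pm(z)h$ be the square integrable solution of the homogeneous equation in this half-strip with the trace $h$. The Dirichlet-to-Neumann map $M_k^\pm(z)$ is defined by $(M_k^\pm h,\gamma_kv)_X=\fh_z(\Pi_k^\pm h,v)$, with integration over the half-strip. The above integration by parts yields
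\begin{gather}
R\gamma_k^*=\tfrac12(\cE_k-R\cF_k),\qquad \gamma_kR=\tfrac12(\cE_k^*-\cF_k(\overline z)^*R),\qquad \Pi_k^\pm=\cE_k^\pm-R_k^\pm\cF_k^\pm,\label{3.2}\\
M_k^\pm=I+(\cE_k^\pm)^*\cF_k^\pm(z)-\cF_k^\pm(\overline z)^*R_k^\pm(z)\cF_k^\pm(z).\label{3.3}
\end{gather}
Since $M_k^\pm(\overline z)=M_k^\pm(z)^*$, we have
\begin{equation}\label{3.4}
A_k^\pm:=-\IM M_k^\pm(z)=\eta\,\Pi_k^\pm(z)^*\Pi_k^\pm(z)=\eta\,\Pi_k^\pm(\overline z)^*\Pi_k^\pm(\overline z).
\end{equation}
Put $B(l,k):=\gamma_l\Pi_k^+$ for $l\geqslant k$. By the uniqueness of solutions, for $k\leqslant l\leqslant n$,
\begin{equation}\label{3.5}
B(n,k)=B(n,l)B(l,k),\qquad g(n,k)=B(n,l)g(l,k),\qquad g(k,k)^{-1}=M_k^-+M_k^+ .
\end{equation}

For a cell $c$, let $\cH^c$ be the operator in the perforated rectangle $Q_0$ with the Dirichlet condition on $\p Q_0$, and let $\sigma(c)$ be its spectrum. The extension operator in (A1) and the minimax principle give $s_n((\cH^c-\iu)^{-1})\leqslant C/n$. For $z\notin\sigma(c)$, let $\Lambda(z;c)$ be the Dirichlet-to-Neumann map of the cell, acting in $X\oplus X$. It is given by (\ref{3.3}) with $(\cE_0^+,\cE_1^-)$, $(\cF_0^+,\cF_1^-)$ and $(\cH^c-z)^{-1}$ in place of $\cE_k^\pm$, $\cF_k^\pm$ and $R_k^\pm$. On $X^{n+1}$, with components numbered $0,\dots,n$, we consider the tridiagonal matrix
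\begin{equation}\label{3.6}
\cJ:=M_0^-+\sum_{k=0}^{n-1}\Lambda(z;c_k)+M_n^+ .
\end{equation}
Here $M_0^-$ acts on the component $0$, $\Lambda(z;c_k)$ on the components $k$, $k+1$, and $M_n^+$ on the component $n$. The operator $\cJ-2I$ is compact, and $\cJ^{-1}=(g(l,k))_{0\leqslant l,k\leqslant n}$.

\begin{lemma}\label{lm3.1}
We have $\|\chi_kR(\iu)\|_2\leqslant C$. Let $F(z)$ be any of the functions $g(l,k)$, $M_k^\pm$, $B(l,k)$, $\chi_lR\gamma_k^*$, $\chi_l\Pi_k^\pm$. Up to a constant multiple of the identity, $F$ is Hilbert--Schmidt, and for almost every $E$ it has a limit $F(E+\iu0)$ in the Hilbert--Schmidt norm. For each bounded interval $I$,
\begin{equation}\label{3.7}
\big|\{E\in I:\|F(E+\iu\eta)\|>\lambda\}\big|\leqslant C/\lambda,\qquad \lambda>0,\quad 0\leqslant\eta\leqslant1 .
\end{equation}
The constants depend only on $I$, $b$, $d$ and $C_0$.
\end{lemma}

\begin{proof}
In $Q_k$, the function $R(\iu)f$ is the sum of $(\cH^{c_k}-\iu)^{-1}\chi_kf$ and of the solution of the homogeneous equation with the traces $\gamma_kR(\iu)f$, $\gamma_{k+1}R(\iu)f$. Both terms define Hilbert--Schmidt operators, the second one by (\ref{3.1}) and (\ref{3.2}). This proves the first claim. The same argument applies to $R_l^\pm$.

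We use two known facts. Let $\mathcal A$ be self-adjoint and $Y_1$, $Y_2$ be Hilbert--Schmidt. Then $Y_1^*(\mathcal A-z)^{-1}Y_2$ has boundary values in the Hilbert--Schmidt norm almost everywhere \cite[\S6.1]{Ya}. This function is the Cauchy transform of a measure with values in a Hilbert space and of variation at most $\|Y_1\|_2\|Y_2\|_2$. So it obeys (\ref{3.7}) with the constant $C\|Y_1\|_2\|Y_2\|_2$, by the vector-valued weak type $(1,1)$ inequality \cite[Ch.~II, \S5]{St}.

Each $F$ is a polynomial in $z$ plus a finite sum of such expressions multiplied by powers of $z$. For $g$, $M_k^\pm$ and $B$ this follows from (\ref{3.2}) and (\ref{3.3}); note that the second formula in (\ref{3.2}) holds for $\gamma_lR_k^+$, $l>k$, as well. For the last two functions we also use $\chi_lR(z)=\chi_lR(\iu)+(z-\iu)\chi_lR(\iu)R(z)$ and its analogue for $R_k^\pm$.
\end{proof}

It follows from (\ref{3.7}) that for measurable $O\subset I$
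\begin{equation}\label{3.8}
\int_O\|F(E+\iu\eta)\|^{1/2}\,dE\leqslant C|O|^{1/2}.
\end{equation}
For almost every $E$, identities (\ref{3.5}) remain valid at $z=E+\iu0$, and $\cJ$ is invertible there with the same formula for the inverse.

We shall repeatedly use unique continuation \cite[Theorem~XIII.63]{RS}: a $W^2_{2,\mathrm{loc}}$-function with $|\Delta u|\leqslant C|u|$ in a connected open set vanishes identically if it vanishes on a ball.

\begin{lemma}\label{lm3.2}
Let $c(t)$ be a family of type (H), (V) or (R), and let $\Lambda(z,t):=\Lambda(z;c(t))$.
\begin{enumerate}
\item[(a)] If $E_0\notin\sigma(c(t_0))$, then $\Lambda-I$ is holomorphic in the trace norm in a complex neighborhood of $(E_0,t_0)$, and $s_n(\Lambda-I)\leqslant Cn^{-2}$ there. Moreover, $\Lambda(E_0,\cdot)$ is meromorphic in a complex neighborhood of $\cI$, with principal parts of finite rank.
\item[(b)] For the families in (A3), the operator $\p_t\Lambda(E,t)$ is non-negative and injective whenever $E\in\R\setminus\sigma(c(t))$. Each $E$ belongs to $\sigma(c(t))$ for at most countably many $t$.
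\item[(c)] For the families (i), (ii) in (A2) and $E\notin\sigma(c_\circ)$, we have $\|\Lambda(E,t)-\Lambda(E;c_\circ)\|\to0$ as $t\to+0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the cases (V) and (R) the form is linear in $t$. In the case (H) we change variables by
\[
x\mapsto x+(t/t_0-1)\beta(x)(x-y),
\]
where the cut-off $\beta$ equals one near $y+t_0\omega$ and is supported in $(b,1-b)\times(0,d)$. We get a form on a fixed space that is holomorphic in $t$ near $t_0$. The change of variables does not affect $\cE$ and $\cF$. The first assertion now follows from (\ref{3.1}) and (\ref{3.3}). The second one follows from the analytic Fredholm theorem, applied successively along the connected set $\cI$.

(b) Let $u$ be the solution in the cell with the traces $h\in X\oplus X$. Then $(\p_t\Lambda h,h)$ equals
\[
\frac1t\int_{\p\theta^0}|\p_\nu u|^2\,(x-y)\cdot\nu\,ds,\qquad \int W|u|^2\,dx,\qquad\int_{\p\theta^1}|u|^2\,ds
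\]
in the cases (H), (V), (R) respectively. The first expression is Hadamard's formula, with $\nu$ the outward normal to the hole. The factor $(x-y)\cdot\nu$ is non-negative, and it is positive on an arc. If one of these expressions vanishes, then $u$ vanishes on an open set or has zero Cauchy data on an arc. By unique continuation $u=0$, so $h=0$. The same formulas give the derivatives of the analytic eigenvalue branches of $\cH^{c(t)}$. Hence these branches increase strictly.

(c) Case (ii) is immediate. Case (i) is the classical fact that a shrinking hole disappears, cf.\ \cite{RT}. We recall the argument. Solutions extend into the hole with a uniformly bounded $W_2^1$-norm, and the Robin term is $O(t|\ln t|)\|u\|^2_{W_2^1}$. Test functions vanishing near $y$ are dense in the form domain of $\cH^{c_\circ}$. By compactness, $(\cH^{c(t)}-E)^{-1}$ is therefore bounded for small $t$ and converges strongly to $(\cH^{c_\circ}-E)^{-1}$. In (\ref{3.3}) it stands between fixed compact operators.
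\end{proof}

\section{Opaque configurations}

A \emph{word} is a finite sequence of cells. We call a word of length $p$ \emph{opaque} at $E\in\R$ if two conditions hold. First, $E\notin\sigma(c)$ for each of its cells. Second, for the periodic repetition of the word, the equation $(\cH-E)u=0$ has no non-zero Floquet solution, that is, no solution with $u(x_1+p,x_2)=e^{\iu\vartheta}u(x)$, $\vartheta\in\R$.

Take a family $c(t)$ from (A2). In the cases (i) and (ii), an \emph{alphabet} consists of $c_\circ$ and of cells $c(t_i)$ with $t_i\downarrow0$. In the case (iii), it consists of cells $c(t_i)$ with $t_i\to+\infty$.

\begin{lemma}\label{lm4.1}
For every alphabet and almost every $E$ there is a word in this alphabet that is opaque at $E$.
\end{lemma}

\begin{proof}
We exclude from the start the spectra of all letters, which form a countable set.

Consider first the case (iii). Suppose that for infinitely many $i$ the one-letter word $c(t_i)$ has a Floquet solution $u_i$. We take the period $s<x_1<s+1$, where $s_1<s<s_2$, and normalize $u_i$ in $L_2$ on it. The energy identity bounds $\|u_i\|_{W_2^1}$ and $t_i\int W|u_i|^2$. A subsequence converges, weakly in $W_2^1$ and strongly in $L_2$, to a function $u\neq0$ vanishing almost everywhere on $\{W>0\}$. Functions with this property vanish near both ends of the period, so they are admissible test functions for every $\vartheta$. Hence $E$ is an eigenvalue of the form with the potential $V_0$, restricted to such functions. This form has discrete spectrum, which proves the lemma in the case (iii).

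Now consider the cases (i) and (ii). If $E<\mu_1^2$, the word $c_\circ$ is opaque. Let $\mu_m^2<E<\mu_{m+1}^2$ and $q_j:=(E-\mu_j^2)^{1/2}$ for $j\leqslant m$. The functions $1,q_1,\dots,q_m$ of $E$ are analytic and linearly independent. So we may assume that the numbers $2\pi,q_1,\dots,q_m$ are rationally independent.

\smallskip
\emph{Step 1: one scatterer.} Where the strip is empty, we write a solution as $u=\sum u_j(x_1)\phi_j$. We define its amplitudes $\alpha=(\alpha^+,\alpha^-)\in\C^{2m}$ by
\[
u_j=\alpha_j^++\alpha_j^-,\qquad u_j'=\iu q_j(\alpha_j^+-\alpha_j^-),\qquad j\leqslant m.
\]
An empty cell multiplies $\alpha$ by $U:=\mathrm{diag}(e^{\iu q_j},e^{-\iu q_j})$. The positive powers of $U$ are dense in the torus $\mathbb T$ of all matrices $\mathrm{diag}(e^{\iu\varphi_j},e^{-\iu\varphi_j})$.

Let $\kappa_j(z):=(\mu_j^2-z)^{1/2}$ with $\RE\kappa_j>0$, so that $\kappa_j(E+\iu0)=-\iu q_j$ for $j\leqslant m$. The Dirichlet-to-Neumann map of the empty half-strip is $M_\circ=\mathrm{diag}(\kappa_j/\mu_j)$. We put $c_*:=c(t_i)$ in $Q_0$ and define
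\[
\cJ_*:=\Lambda(E;c_*)+M_\circ(E+\iu0)\oplus M_\circ(E+\iu0).
\]
If a solution in $Q_0$ has the traces $h$, then $\rho:=\cJ_*h$ has the components
\begin{equation}\label{4.1}
\rho_{0,j}=\mu_j^{-1}\big(\kappa_ju_j(0)-u_j'(0)\big),\qquad \rho_{1,j}=\mu_j^{-1}\big(\kappa_ju_j(1)+u_j'(1)\big).
\end{equation}
For $j\leqslant m$ they equal $2\kappa_j\mu_j^{-1}$ times the incoming amplitudes $\alpha_j^+(0)$ and $\alpha_j^-(1)$. The components with $j>m$ vanish exactly when $u$ extends to a bounded solution in the strip with the single scatterer $c_*$.

For the empty cell the operator $\cJ_*$ is invertible. By Lemma~\ref{lm3.2}(c), it is invertible for $c_*$ as well if $i$ is large. Then the bounded solutions are parametrized by the incoming amplitudes. By continuity, for large $i$ they are also parametrized by $\alpha(0)$, and
\[
\alpha(1)=\sT\alpha(0),\qquad \sT\to U\quad\text{as }i\to\infty .
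\]
The equation is real and the Wronskian of two solutions is conserved. Hence $\sT\in Sp(2m,\R)$ in the coordinates $(u_j,u_j')_{j\leqslant m}$. The eigenvalues of $U$ are simple and unimodular, and the spectrum of a real symplectic matrix is invariant under $\lambda\mapsto1/\overline\lambda$. So we can fix $i$ such that the eigenvalues of $\sT$ are simple and unimodular and its diagonal entries in the coordinates $\alpha$ are non-zero.

\smallskip
\emph{Step 2: every mode is reflected.} Let the only non-zero incoming amplitude be $\alpha_j^+(0)=1$. By (\ref{4.1}),
\[
\alpha_j^-(0)=2\kappa_j\mu_j^{-1}(G_j-G_j^\circ)(E+\iu0),\qquad G_j(z):=(g(z;0,0)e_j,e_j)_X .
\]
Here $g$ refers to the strip with one scatterer, and $G_j^\circ=\mu_j/(2\kappa_j)$ is the same function for the empty strip. For real $z$ below the spectrum,
\[
G_j(z)=\max_v\big(2\RE(\gamma_0v,e_j)_X-\fh_z(v,v)\big).
\]
For the empty strip the unique maximizer $v_\circ$ is a multiple of $e^{-\kappa_j|x_1|}\phi_j$, and it vanishes on no open set. Hence $G_j<G_j^\circ$ for a Dirichlet hole and for the potential $t_iW$. For a Robin hole $\theta$, the trial function $v_\circ$ gives
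\[
G_j-G_j^\circ\geqslant\int_\theta\big(|\nabla v_\circ|^2+|z||v_\circ|^2\big)dx-\int_{\p\theta}a|v_\circ|^2ds,
\]
which is positive for large negative $z$ by the trace inequality in $\theta$. Thus $G_j-G_j^\circ$ is not identically zero. It is a difference of Herglotz functions, so its boundary values are non-zero almost everywhere. After removing a null set of energies, for all $i$ and $j$ at once, we have $\alpha_j^-(0)\neq0$ for each $j\leqslant m$.

\smallskip
\emph{Step 3: a hyperbolic product.} Let $\mathsf G$ be the closure of the set of finite products of $U$ and $\sT$. The inverses of both matrices are limits of their positive powers. So $\mathsf G$ is a closed subgroup of $Sp(2m,\R)$, and it contains $\mathbb T$. Let $\mathfrak g$ be its complexified Lie algebra.

The coordinates $\alpha_j^\pm$ have the distinct weights $\pm\varphi_j$ with respect to $\mathbb T$. The roots of $\mathfrak{sp}(2m,\C)$ are the differences of distinct weights, and the root spaces are one-dimensional. Therefore $\mathfrak g$ is the sum of the complexified Lie algebra of $\mathbb T$ and of the root spaces for some set $\Phi$ of roots. Since $\mathsf G$ is real, $\Phi=-\Phi$. If the sum of two elements of $\Phi$ is a root, it belongs to $\Phi$.

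Call two weights equivalent if they coincide or their difference lies in $\Phi$. By the above, this is an equivalence relation. The coordinate subspaces corresponding to its classes are exactly the minimal non-zero $\mathfrak g$-invariant subspaces of $\C^{2m}$. The matrix $\sT$ normalizes $\mathfrak g$, so it permutes these subspaces. Its diagonal entries are non-zero, so it preserves each of them.

Take the solution from Step~2 and project $\alpha(0)$ and $\alpha(1)$ onto the subspace of the class of $\varphi_j$. The projections are again related by $\sT$, and they have the same incoming amplitudes. By uniqueness, they coincide with $\alpha(0)$ and $\alpha(1)$. Since $\alpha_j^-(0)\neq0$, the weight $-\varphi_j$ is equivalent to $\varphi_j$. Thus $\pm2\varphi_j\in\Phi$ for all $j$, and $\mathsf G$ contains the product of the groups $SL(2,\R)$ acting in the individual modes. In particular, it contains a matrix without unimodular eigenvalues. This property is open and is invariant under cyclic permutations of factors. Hence it holds for some product
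\begin{equation}\label{4.2}
U^{n_p}\sT\cdots U^{n_1}\sT,\qquad p\geqslant1,\quad n_s\geqslant0 .
\end{equation}

\emph{Step 4: the word.} Let $N\to\infty$ along a sequence on which $U^N\to I$. Consider the word made of $p$ copies of $c_*$, the $s$-th copy being followed by $n_s+N$ empty cells. Suppose that it has a Floquet solution for infinitely many $N$. Let $h^s$ be the traces of this solution on the two ends of the $s$-th scatterer. They are not all zero, and we normalize them by $\max_s\|h^s\|=1$.

We solve $u_j''=\kappa_j^2u_j$, $j>m$, in the empty stretches and use (\ref{4.1}). It follows that the part of $\cJ_*h^s$ with $j>m$ has the norm $O(e^{-\kappa_{m+1}N})$. The remaining part is bounded and lies in a finite-dimensional space. Since $\cJ_*$ is invertible, the $h^s$ converge along a subsequence to the traces of bounded solutions of the problem with one scatterer, not all of them zero. We may assume that $\vartheta$ converges too. The amplitudes $\alpha^s$ of these solutions on the left of the scatterers satisfy
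\[
\alpha^{s+1}=U^{n_s}\sT\alpha^s,\qquad \alpha^{p+1}=e^{\iu\vartheta}\alpha^1 .
\]
So the product (\ref{4.2}) has a unimodular eigenvalue, which is a contradiction.
\end{proof}

\section{Absence of absolutely continuous spectrum}

In this section we suppose (A1) and (A2). For $k\leqslant l$ we have
\[
\chi_{>l}R(z)\chi_{<k}=\Pi_l^+(z)\,g(l,k)\,\Pi_k^-(\overline z)^* .
\]
By (\ref{3.4}), this gives two expressions for the same quantity:
\begin{equation}\label{5.1}
T_{k,l}(z):=\eta^2\|\chi_{>l}R(z)\chi_{<k}\|_2^2=\tr\big(A_l^+\,g(l,k)\,A_k^-\,g(l,k)^*\big).
\end{equation}
By Lemma~\ref{lm3.1}, the right hand side has a limit at $E+\iu0$ for almost every $E$. Up to a factor $4$, this limit is the total transmission coefficient of the strip. We shall prove that it is zero, and then that this excludes absolutely continuous spectrum.

\begin{lemma}\label{lm5.1}
For each $\bc$ and almost every $E$, the number $T(E;\bc):=T_{k,l}(E+\iu0)$ does not depend on $k\leqslant l$. For almost every $E$ it is almost surely equal to a non-random number $T_0(E)$.
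\end{lemma}

\begin{proof}
We have
\[
0\leqslant T_{k,l}-T_{k,l+1}=\eta^2\|\chi_lR\gamma_k^*\,\Pi_k^-(\overline z)^*\|_2^2\leqslant\eta\,\|A_k^-\|\,\|\chi_lR\gamma_k^*\|_2^2 .
\]
By Lemma~\ref{lm3.1}, the right hand side tends to zero for almost every $E$. The operator $\cH$ is real, so $R(z)$ equals its transpose, and the same argument applies to $T_{k,l}-T_{k-1,l}$. Thus $T(E;\bc)$ is invariant under the shift of $\bc$, and this shift is ergodic.
\end{proof}

Given half-infinite sequences $\bc^-$, $\bc^+$ and a word $w$ of length $n$, we write $\bc^-w\bc^+$ for their concatenation, with $w$ occupying $0<x_1<n$.

\begin{lemma}\label{lm5.2}
There are an alphabet and sequences $\bc^\pm$ such that for every word $w$ in this alphabet $T(E;\bc^-w\bc^+)=T_0(E)$ for almost every $E$.
\end{lemma}

\begin{proof}
Fix $E$ and $\bc^\pm$ such that the maps $M^\pm$ of the two half-strips have boundary values at $E$. Let $\Lambda_0,\dots,\Lambda_{n-1}$ be operators in $X\oplus X$, and form the matrix $\cJ$ as in (\ref{3.6}). If it is invertible, let $K$ be the entry $(n,0)$ of $\cJ^{-1}$ and put
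\[
\mathcal T(\Lambda_0,\dots,\Lambda_{n-1}):=\tr(A^+KA^-K^*).
\]
This function is continuous in the operator norm. By Lemma~\ref{lm5.1} and independence, for almost every pair $(E,\bc^\pm)$ and every $n$, the following holds for almost all $c_0,\dots,c_{n-1}$:
\begin{equation}\label{5.2}
E\notin\bigcup_k\sigma(c_k),\qquad\cJ\text{ is invertible},\qquad\mathcal T\big(\Lambda(E;c_0),\dots,\Lambda(E;c_{n-1})\big)=T_0(E).
\end{equation}

Write $c_k=c(\xi_k,t_k)$ as in (A2), and condition on the event that all $n$ marks lie in $\Xi$. Fix all the variables except one parameter $t=t_k$. For almost every choice of them, (\ref{5.2}) holds for uncountably many $t$, since the law of $t$ has no atoms. By Lemma~\ref{lm3.2}(a) and the meromorphic Fredholm theorem \cite[Theorem~XIII.13]{RS}, $K(t)$ is meromorphic near $\cI$. So is $\tr(A^+K(t)A^-K(\overline t)^*)$, and this function must be the constant $T_0(E)$. Thus (\ref{5.2}) holds for all $t\in\cI$ outside a discrete set.

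We may therefore replace the law of $t_k$ by a fixed law on $\cI$ with a positive density, and (\ref{5.2}) remains true almost surely. We do this for $k=0,\dots,n-1$ in turn. Let $\mathbb Q$ be the resulting law of one pair $(\xi,t)$. Let $\mathcal S(E)$ be the support of the distribution of $\Lambda(E;c(\xi,t))$ under $\mathbb Q$, in the separable space of compact perturbations of the identity. By continuity, $\mathcal T=T_0(E)$ at each point of $\mathcal S(E)^n$ where $\cJ$ is invertible.

By Fubini's theorem, for $\mathbb Q$-almost every $(\xi,t)$ we have $\Lambda(E;c(\xi,t))\in\mathcal S(E)$ for almost every $E$. We choose one mark $\xi$ and a sequence $t_i$ with this property, tending to $0$ or to $+\infty$ as required for an alphabet. In the cases (i) and (ii), Lemma~\ref{lm3.2}(c) shows that $\Lambda(E;c_\circ)\in\mathcal S(E)$ as well. Finally, we fix $\bc^\pm$ for which the above holds for almost every $E$. For each word in the alphabet, $\cJ$ is invertible for almost every $E$ by Lemma~\ref{lm3.1}. The lemma follows.
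\end{proof}

\begin{lemma}\label{lm5.3}
$T_0(E)=0$ for almost every $E$.
\end{lemma}

\begin{proof}
Take the alphabet and $\bc^\pm$ from Lemma~\ref{lm5.2}. Let a word $w$ be opaque at $E_0$. Let $\cJ_w(E):=\sum_{k\in\Z}\Lambda(E;c_k)$ be the tridiagonal matrix in $\ell_2(\Z;X)$ for the periodic repetition of $w$. The Floquet fibers of $\cJ_w(E_0)$ are compact perturbations of $2I$. They depend continuously on $\vartheta$ and have trivial kernels. So $\cJ_w(E)$ is invertible for $E$ in a compact interval $I$ around $E_0$. Conjugating by the weights $e^{\pm\delta k}$ with a small $\delta>0$, we see that the entries of the inverse are $O(e^{-\delta|k-l|})$, uniformly on $I$.

Consider the configuration $\bc^-w^{2N}\bc^+$, and let $n$ be the length of $w^{2N}$. For almost every $E\in I$, the sequence $g(E+\iu0;k,0)$ satisfies the rows $0<k<n$ of the equation $\cJ_w(E)u=0$. We cut this sequence off to $0<k<n$ and apply $\cJ_w(E)^{-1}$. Together with (\ref{3.5}) this gives
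\[
\|g(n,0)\|\leqslant\|B(n,n/2)\|\,\|g(n/2,0)\|\leqslant Ce^{-\delta n/2}\|B(n,n/2)\|\sum_{k\in\{0,1,n-1,n\}}\|g(k,0)\| .
\]
The norms on the right satisfy (\ref{3.7}) uniformly in $N$, since the word has only finitely many letters. Hence $\|g(E+\iu0;n,0)\|\to0$ in measure on $I$ as $N\to\infty$. The operators $A_0^-$ and $A_n^+$ in (\ref{5.1}) do not depend on $N$. By Lemma~\ref{lm5.2}, $T_0=0$ almost everywhere on $I$. By Lemma~\ref{lm4.1}, countably many such intervals cover almost all of $\R$.
\end{proof}

\begin{lemma}\label{lm5.4}
Almost surely $\cH$ has no absolutely continuous spectrum.
\end{lemma}

\begin{proof}
Take a real $f\in L_2(Q_0)$ with $\|f\|\leqslant1$. Let $f_k$ be its translate to $Q_k$, restricted to $\Omega^\bc$. Let $\mu$ be the spectral measure of $f_0$. It suffices to prove that $\mu'(E)=0$ almost surely for almost every $E$, since countably many such functions and their translates form a total set.

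Put $u:=(\IM R(z))f_0$ and $q:=(u,f_0)$. If the derivative $\mu'(E)$ exists and is finite, then as $\eta\to0$
\begin{equation}\label{5.3}
q\to\pi\mu'(E),\qquad \eta\|u\|^2=\int\frac{\eta^3\,d\mu(\lambda)}{((\lambda-E)^2+\eta^2)^2}\to\frac\pi2\,\mu'(E).
\end{equation}
By Lemma~\ref{lm3.1}, $\EE\tr(\chi_0\IM R(z)\chi_0)$ is a finite positive harmonic function of $z$. So for almost every $E$ it is bounded by some $C_E$ as $\eta\to0$. We fix $E$ such that this bound holds, and such that almost surely (\ref{5.3}) holds and $T_{0,0}(E+\iu\eta)\to0$.

Let $\delta>0$ and $L:=\lceil\delta/\eta\rceil$. Define
\[
Z:=\eta\sum_{|k|\leqslant L}\tr(\chi_k\IM R\,\chi_k),\qquad Y_k^+:=\eta\|\chi_{>k+L+1}Rf_k\|^2,\qquad Y_k^-:=\eta\|\chi_{<k-L}Rf_k\|^2 .
\]
Since $\IM R\geqslant0$, the Cauchy--Schwarz inequality gives $\eta\sum_{|k|\leqslant L}\|\chi_ku\|^2\leqslant qZ$. Since $\cH$ and $f_0$ are real, $|u|\leqslant|Rf_0|$ pointwise. Hence
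\begin{equation}\label{5.4}
\eta\|u\|^2-qZ\leqslant Y_0^++Y_0^- .
\end{equation}
On the other hand, the functions $f_k$ are orthogonal and $\|\chi_{>0}R\chi_{<0}\|_2=\|\chi_{<0}R\chi_{>0}\|_2$. Therefore
\[
T_{0,0}(z)\geqslant\frac\delta L\sum_{k=-L}^{-1}Y_k^+,\qquad T_{0,0}(z)\geqslant\frac\delta L\sum_{k=0}^{L-1}Y_k^- .
\]
By concavity and stationarity, $\EE\min\{Y_0^\pm,1\}\leqslant\EE\min\{T_{0,0}/\delta,1\}\to0$. So the right hand side of (\ref{5.4}) tends to zero in probability.

For small $\eta$ we have $\EE Z\leqslant3\delta C_E$, and so $\PP(Z>\frac14)\leqslant12\,\delta C_E$. On the event $Z\leqslant\frac14$, the left hand side of (\ref{5.4}) is at least $\frac\pi4\mu'(E)+o(1)$, by (\ref{5.3}). Thus $\PP(\mu'(E)>0)\leqslant12\,\delta C_E$. Since $\delta$ is arbitrary, the lemma is proved.
\end{proof}

\section{Exponential decay}

In this section we complete the proof of Theorem~\ref{th1}. We first show that the absence of absolutely continuous spectrum gives some decay. The multiplicative property (\ref{3.5}) then makes this decay exponential.

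\begin{lemma}\label{lm6.1}
Let $\bc$ be such that $\cH$ has no absolutely continuous spectrum. Then for each bounded interval $I$
\[
\int_I\|B(E+\iu0;n,0)\|^{1/2}\,dE\to0,\qquad n\to\infty .
\]
\end{lemma}

\begin{proof}
We put an absorber on the section $x_1=n$. Namely, we define
\[
D_n:=(g(n,n)+\iu)^{-1}g(n,0),\qquad F_n:=g(0,0)-g(0,n)D_n .
\]
The matrix $(g(l,k))_{l,k\in\{0,n\}}$ has a non-negative imaginary part. We add $\iu$ to its entry $(n,n)$ and evaluate the quadratic form on the vector $(h,-D_nh)$. The result is $(F_nh,h)$, and hence $\IM F_n\geqslant D_n^*D_n$.

The function $\psi(z):=\tr\IM g(0,0)=\eta\|R\gamma_0^*\|_2^2$ is the Poisson integral of a singular measure. So $\psi(E+\iu0)=0$ almost everywhere. By (\ref{3.2}), $g(n,0)=-\frac12\gamma_nR\cF_0$ for $n\geqslant1$. For fixed $z$, the operators $\gamma_nR(z)$ are uniformly bounded and tend to zero strongly. Hence $\|g(0,n)\|_2=\|g(n,0)\|_2\to0$. Since $\|(g(n,n)+\iu)^{-1}\|\leqslant1$, the non-negative harmonic functions $\psi_n:=\tr\IM F_n$ converge to $\psi$ pointwise in the upper half-plane.

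Both $\psi_n$ and the constant $1$ dominate the Poisson integral of $\min\{\psi_n(\cdot+\iu0),1\}$. For $\eta\leqslant|I|$, the Poisson kernel centered at a point of $I$ gives the mass at least $\frac14$ to $I$. Therefore
\[
\int_I\min\{\|D_n(E+\iu0)\|^2,1\}\,dE\leqslant4\int_I\min\{\psi_n(E+\iu\eta),1\}\,dE .
\]
We let first $n\to\infty$ and then $\eta\to0$. This shows that $\|D_n(E+\iu0)\|\to0$ in measure on $I$. By (\ref{3.5}),
\[
B(n,0)=(g(n,n)+\iu)\,D_n\,(M_0^-+M_0^+).
\]
The outer factors satisfy (\ref{3.7}) uniformly in $n$. So $\|B(n,0)\|\to0$ in measure, and (\ref{3.8}) gives the convergence of the integrals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
The first assertion is Lemma~\ref{lm5.4}. In the rest of the proof all functions are taken at $E+\iu0$. By Lemma~\ref{lm6.1}, estimate (\ref{3.8}) and dominated convergence,
\[
\int_I\EE\|B(n,0)\|^{1/2}\,dE\to0 .
\]
Hence for almost every $E$ there is $n$ with $\EE\|B(n,0)\|^{1/2}<1$. By Jensen's inequality, $\EE\ln\|B(n,0)\|<0$ for this $n$.

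By (\ref{3.8}), the quantities $\ln^+\|B(1,0)\|$ and $\ln^+\|\chi_0\Pi_0^+\|$ have finite expectations for almost every $E$. We apply Kingman's subadditive ergodic theorem to the first identity in (\ref{3.5}). It shows that almost surely, for every $k$,
\[
\lim_{n\to\infty}\frac1n\ln\|B(n,k)\|=\inf_n\frac1n\EE\ln\|B(n,0)\|=:-\varkappa_+(E)<0 .
\]
Next, $\chi_n\Pi_k^+=\chi_n\Pi_n^+B(n,k)$. The sequence $\ln^+\|\chi_n\Pi_n^+\|$ is stationary and integrable, so it is $o(n)$ almost surely. The same arguments apply to the left half-strips and give a number $\varkappa_-(E)>0$. Put $\varkappa:=\min\{\varkappa_+,\varkappa_-\}$, and put $\varkappa:=1$ on the null set where this is undefined. We have shown that for almost every $E$, almost surely, for every $k$,
\begin{equation}\label{6.1}
\limsup_{n\to\pm\infty}\frac1{|n|}\ln\|\chi_n\Pi_k^\pm(E+\iu0)\|\leqslant-\varkappa(E).
\end{equation}
Finally, $\chi_nR\chi_0=\chi_n\Pi_1^+\,\gamma_1R\chi_0$ for $n\geqslant1$ and $\chi_nR\chi_0=\chi_n\Pi_0^-\,\gamma_0R\chi_0$ for $n\leqslant-1$. The last factors are the transposes of $\chi_0R\gamma_1^*$ and $\chi_0R\gamma_0^*$, so they have boundary values. This proves (\ref{2.1}).
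\end{proof}

\section{Pure point spectrum}

In this section we prove Theorem~\ref{th2}. Estimate (\ref{6.1}) may fail on a null set of energies, and we have to show that this set carries no spectral mass.

Let $P(\cdot)$ be the spectral projections of $\cH$, and let $\widehat\gamma:=(\gamma_0,\gamma_1)$. We define
\[
\widehat g(z):=\widehat\gamma R(z)\widehat\gamma^*=\big(M_0^-\oplus M_1^++\Lambda(z;c_0)\big)^{-1},\qquad \Sigma(\cdot):=\widehat\gamma P(\cdot)\widehat\gamma^*,\qquad\varrho:=\tr\Sigma .
\]
By (\ref{3.1}) and (\ref{3.2}), $\int(1+\lambda^2)^{-1}d\varrho(\lambda)<\infty$. The function $\pi^{-1}\IM\widehat g$ is the Poisson integral of $\Sigma$.

\begin{lemma}\label{lm7.1}
If a Borel set $\Delta$ does not meet $\sigma(c_0)$ and $\varrho(\Delta)=0$, then $P(\Delta)=0$.
\end{lemma}

\begin{proof}
We may assume that $\Delta$ lies in a compact interval disjoint from $\sigma(c_0)$. Let $f=P(\Delta)f$. Since $\widehat\gamma P(\Delta)=0$, the function $R(z)f$ vanishes on both ends of $Q_0$. Hence $\chi_0R(z)f=(\cH^{c_0}-z)^{-1}\chi_0f$. We integrate this identity over a contour that encloses the interval and no point of $\sigma(c_0)$, and we get $\chi_0f=0$.

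So every function in the range of $P(\Delta)$ vanishes in $Q_0$. Choose $\beta$ with $\cH+\beta\geqslant0$ and put $v(x,s):=\cosh(s\sqrt{\cH+\beta})f$. This function solves the elliptic equation $\Delta_xv+\p_s^2v=(V+\beta)v$ in the connected set $\Omega^\bc\times\R$, and it vanishes for $x\in Q_0$. By unique continuation, $f=0$.
\end{proof}

\begin{lemma}\label{lm7.2}
Fix all cells except $c_0=c(t)$, where $c(t)$ is a family from (A3). If $\mathcal N\subset\R$ is a Borel set of measure zero, then $P\big(\mathcal N\setminus\sigma(c(t))\big)=0$ for almost every $t\in\cI$.
\end{lemma}

\begin{proof}
We indicate the dependence on $t$ explicitly, and a prime denotes $\p_t$. Let $E_0\notin\sigma(c(t_0))$. Choose a small open interval $I\ni E_0$ and $r>0$ such that Lemma~\ref{lm3.2}(a) applies for $z$ near $\overline I$ and complex $t$ with $|t-t_0|\leqslant4r$. Put $J:=(t_0-r,t_0+r)$. Countably many rectangles $I\times J$ cover the open set $\{(E,t):E\notin\sigma(c(t))\}$. By Lemma~\ref{lm7.1}, it suffices to prove that $\varrho_t(\mathcal N\cap I)=0$ for almost every $t\in J$.

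For $E\in I$ and small $\eta$, consider the determinant
\[
D(t):=\det\big(I+\widehat g(z,t_0)(\Lambda(z,t)-\Lambda(z,t_0))\big).
\]
It is holomorphic for $|t-t_0|<4r$, and $D(t_0)=1$. By Lemma~\ref{lm3.2}(a),
\[
|D(t)|\leqslant\prod_{n\geqslant1}\big(1+C\|\widehat g(z,t_0)\|n^{-2}\big)\leqslant e^S,\qquad S:=C\|\widehat g(z,t_0)\|^{1/2}.
\]
By Jensen's formula, $D$ has at most $CS$ zeros $\tau$ in the disc $|t-t_0|\leqslant2r$. By the Borel--Carath\'eodory inequality,
\[
\Big|\frac{D'(t)}{D(t)}-\sum_\tau\frac1{t-\tau}\Big|\leqslant CS,\qquad t\in J,
\]
see \cite[\S3.9, Lemma~$\alpha$]{Ti}. For real $t$ we have $D(t)\neq0$ and $D'/D=\tr(\widehat g(z,t)\Lambda'(z,t))$. Since $\int_\R|\IM(t-\tau)^{-1}|\,dt=\pi$ for non-real $\tau$, we obtain
\begin{equation}\label{7.1}
\int_J\big|\IM\tr\big(\widehat g(z,t)\Lambda'(z,t)\big)\big|\,dt\leqslant C\|\widehat g(z,t_0)\|^{1/2}.
\end{equation}

Replacing $\Lambda'(z,t)$ by $\Lambda'(E,t)$ changes the integrand by at most $C\eta\|\widehat g(z,t)\|$. Since $\|\widehat g\|\leqslant C/\eta$, estimate (\ref{3.8}) shows that the integral of this error over $E\in I$ is $O(\eta^{1/2})$, uniformly in $t\in J$.

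Write $d\Sigma_t=\Theta_t\,d\varrho_t$, where $\Theta_t(E)\geqslant0$ and $\tr\Theta_t(E)=1$. The function $\Lambda'(E,t)$ is non-negative and continuous in $E$. Hence, as $\eta\to0$, the non-negative measures
\[
\pi^{-1}\tr\big(\IM\widehat g(E+\iu\eta,t)\,\Lambda'(E,t)\big)\,dE
\]
converge vaguely on $I$ to $d\nu_t:=\tr(\Theta_t(E)\Lambda'(E,t))\,d\varrho_t$. For an open set $O\subset I$, Fatou's lemma, (\ref{7.1}) and (\ref{3.8}) now give
\[
\int_J\nu_t(O)\,dt\leqslant C\liminf_{\eta\to0}\int_O\|\widehat g(E+\iu\eta,t_0)\|^{1/2}\,dE\leqslant C|O|^{1/2}.
\]
Therefore $\nu_t(\mathcal N\cap I)=0$ for almost every $t\in J$. By Lemma~\ref{lm3.2}(b), $\Lambda'(E,t)$ is injective. So the density of $\nu_t$ with respect to $\varrho_t$ is positive, and $\varrho_t(\mathcal N\cap I)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
We realize the cells as $c(\xi_k,t_k)$ according to (A3). Let $\mathcal G_k$ be the set of energies $E$ with the following properties:
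\begin{itemize}
\item the functions $M_k^-$, $M_{k+1}^+$, $\chi_n\Pi_k^-$, $\chi_n\Pi_{k+1}^+$ have boundary values at $E$ for all $n$;
\item the last two of them satisfy (\ref{6.1});
\item $E$ is not an eigenvalue of the Dirichlet problem in either of the half-strips $x_1<k$ and $x_1>k+1$.
\end{itemize}
This set does not depend on $c_k$. By (\ref{6.1}) and Fubini's theorem, its complement almost surely has measure zero. We apply Lemma~\ref{lm7.2} conditionally on $\xi_k$ and on all the other cells. Almost surely, for every $k$ with $\xi_k\in\Xi$,
\begin{equation}\label{7.2}
P\big(\R\setminus(\mathcal G_k\cup\sigma(c_k))\big)=0 .
\end{equation}
Almost surely there are two such indices. By independence and Lemma~\ref{lm3.2}(b), the countable sets $\sigma(c_k)$ for these two indices are almost surely disjoint. So it suffices to prove the theorem for the part of the spectrum outside $\sigma(c_k)$, where $k$ is an index satisfying (\ref{7.2}). To simplify the notation we take $k=0$.

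By Theorem~\ref{th1}, the measure $\varrho$ is singular. It is a countable sum of the diagonal entries of $\Sigma$. The Poisson integral of a singular measure tends to infinity almost everywhere with respect to this measure. Hence $\|\widehat g(E+\iu\eta)\|\to\infty$ for $\varrho$-almost every $E$.

Take such an energy $E$ in $\mathcal G_0\setminus\sigma(c_0)$. The operator $M_0^-\oplus M_1^++\Lambda(z;c_0)$ has a norm limit at $E+\iu0$, and this limit is not invertible. It is a compact perturbation of $2I$, so its kernel contains a vector $h=(h_0,h_1)\neq0$. Let $u$ be equal to $\Pi_0^-(E+\iu0)h_0$ for $x_1<0$, to $\Pi_1^+(E+\iu0)h_1$ for $x_1>1$, and to the solution with the traces $h$ in $Q_0$. By the local energy estimate, the limits defining $u$ exist locally in $W_2^1$. Since $h$ lies in the kernel, $u$ is a non-zero weak solution of $(\cH-E)u=0$ in the whole perforated strip. By (\ref{6.1}) it belongs to $L_2$, and so it is an eigenfunction.

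Thus, outside $\sigma(c_0)$, the measure $\varrho$ is carried by the countable set of eigenvalues of $\cH$. By Lemma~\ref{lm7.1}, the spectrum outside $\sigma(c_0)$ is pure point.

It remains to check (\ref{2.2}) for an arbitrary eigenfunction $u$ with an eigenvalue $E\notin\sigma(c_0)$. By (\ref{7.2}), $E\in\mathcal G_0$. In the half-strip $x_1>1$,
\[
u-\Pi_1^+(E+\iu\eta)\gamma_1u=-\iu\eta\,R_1^+(E+\iu\eta)u .
\]
The right hand side tends to zero as $\eta\to0$, because $E$ is not an eigenvalue in this half-strip. Hence $u=\Pi_1^+(E+\iu0)\gamma_1u$ there. In the same way, $u=\Pi_0^-(E+\iu0)\gamma_0u$ for $x_1<0$. Now (\ref{2.2}) follows from (\ref{6.1}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let the mark $\xi$ indicate whether $t_k$ is drawn from the absolutely continuous part of its law. The three operators satisfy (A1), (A3) and, respectively, the cases (i), (ii), (iii) of (A2). It remains to apply Theorem~\ref{th2}.
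\end{proof}

\end{document}
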